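\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sL}{\mathsf L}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
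\DeclareMathOperator{\Proj}{Proj}

\title{\MakeUppercase{Fixed point Floer cohomology and closed-string mirror symmetry for Calabi--Yau degenerations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\phi$ be the symplectic monodromy of a maximal semistable degeneration of simply connected projective Calabi--Yau manifolds, of any dimension. We prove that the ring $\bigoplus_d\HF^0(\phi^d)$ is commutative, and that over the smooth locus of its Proj, $Y$, the full Floer algebra is the algebra of polyvector fields. When $Y$ is smooth we obtain $\HF^k(\phi^d)\cong\bigoplus_{p+q=k}H^p(Y,\wedge^q\cT_Y(d))$ for every integer $d$. For threefolds, the case $d=0$ is the exchange of Hodge numbers. We assume no torus fibration, Lagrangian section or Kulikov model, and we use no virtual techniques.
\end{abstract}

\tableofcontents

\section{Introduction}

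The fixed point Floer cohomology groups of the iterates of a monodromy $\phi$ form an algebra. Jeffs, Yao and Zhao \cite{JYZ} computed this algebra for nodal degenerations of curves and matched it with twisted polyvector fields on the mirror. By inverting the Seidel class they also obtained a symplectic cohomology for the singular fiber. Behind their calculation is a prediction about large complex structure limits of Calabi--Yau manifolds, where $\phi$ should be mirror to an ample line bundle. According to a proposal of Perutz and Siebert (see \cite[\S1]{BH} and \cite{JYZ2}), the mirror should be the Proj of the degree-zero part of the Floer algebra. The remaining degrees should then consist of its polyvector fields. We prove this last statement, in all dimensions, wherever the Proj is smooth.

The closest earlier work is by Bai and Haney \cite{BH}. Adapting the methods of Ganatra and Pomerleano \cite{GP,Po} for affine varieties, they show that the degree-zero ring is a finitely generated deformation of a Stanley--Reisner ring. Its commutativity is their Assumption C. They verify it for certain real toric degenerations, and announce work in progress with Krutowski on the general case. In another direction, Groman \cite{Gr1,Gr2} identifies relative symplectic cohomology with polyvector fields on an analytic mirror, given a singular Lagrangian torus fibration satisfying suitable hypotheses. Like ours, his comparison uses brackets with functions and a distinguished class of top degree.

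In \S\ref{sec:B} we give an algebraic criterion for recognizing polyvector fields. In \S\ref{sec:model} we put the monodromy in a standard form, and in \S\ref{sec:ops} we set up the Floer operations. Seidel classes are constructed in \S\ref{sec:seidel}, and the main theorems are proved in \S\ref{sec:A}. The only holomorphic curves that we need to identify are constant sections.

\subsection{Statement of results}

Let $\pi:X\to\Delta$ be the restriction to a disk of a projective family over an algebraic curve. We assume that $X$ is smooth, that $X_0=\sum_{i\in I}D_i$ is a reduced simple normal crossings divisor, and that all nonempty intersections of the $D_i$ are connected. The other fibers are simply connected $n$-folds with trivial canonical bundle. Every degeneration of such manifolds has a model of this kind after base change \cite{KKMS}. We write
\[
K_X\sim\sum a_iD_i,\qquad \min_i a_i=0,
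\]
and call $i$ \emph{essential} if $a_i=0$. The dual complex $B$ of the essential components is the essential skeleton. We assume throughout that the degeneration is \emph{maximal}, that is, $\dim B=n$.

Fix a K\"ahler form on $X$. Let $M$ be a smooth fiber and $\phi$ its monodromy, graded by the relative volume form with divisor $\sum a_iD_i$.

\begin{definition}
The \textbf{monodromy algebra} is $A=\bigoplus_{q}A^q$, where
\[
A^q=\bigoplus_{d\ge0}\HF^q(M,\phi^d),
\]
with the pair-of-pants product. We call $q$ the degree and $d$ the weight, and put $R=A^0=\bigoplus_dR_d$.
\end{definition}

\begin{theorem}\label{thm:ring}
The ring $R$ is generated by $R_1$ and is central in $A$. In particular it is commutative. The scheme $Y=\Proj R$ is reduced, connected and Gorenstein of dimension $n$, and its dualizing sheaf is trivial.
\end{theorem}

The new point here is commutativity. We reprove the Stanley--Reisner degeneration of \cite{BH} along the way, because we need it in a more precise form. Let $\cA^q$ be the sheaf on $Y$ associated with $A^q$. Our main theorem is:

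\begin{theorem}[\textbf{Closed-string mirror symmetry for maximal degenerations}]\label{thm:main}
Each $A^q$ is a finitely generated $R$-module. Over the whole smooth locus of $Y$ there is an isomorphism of sheaves of graded algebras
\[
\cA^\ast\cong\wedge^\ast\cT_Y .
\]
\end{theorem}

Following \cite{JYZ}, we define the \textbf{symplectic cohomology} of the singular fiber with respect to $S\in R_1$ to be $\SH^\ast(X_0;S)=\varinjlim_d\HF^\ast(\phi^d)$, where the maps are multiplication by $S$. In \cite{JYZ} the class $S$ counts sections of the degeneration. We will see in \S\ref{sec:seidel} that such counts span $R_1$. The direct limit is the algebra of sections of $\cA$ over the affine open set $Y_S=\{S\neq0\}$, so we obtain:

\begin{corollary}
Each $\SH^q(X_0;S)$ is a finite module over $\SH^0(X_0;S)=\cO(Y_S)$. If $Y_S$ is smooth, then $\SH^\ast(X_0;S)\cong H^0(Y_S,\wedge^\ast\cT_Y)$ as graded algebras.
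\end{corollary}

\subsection{Homogeneous coordinate rings}

If $Y$ is smooth, Theorem \ref{thm:main} gives $\HF^q(\phi^d)\cong H^0(Y,\wedge^q\cT_Y(d))$ for each $q$ and all large $d$, compatibly with products. For other values of $d$, higher sheaf cohomology appears.

\begin{theorem}[\textbf{Mirror symmetry for all iterates}]\label{thm:all}
If $Y$ is smooth, then for all $k,d\in\ZZ$ there is an isomorphism of vector spaces
\[
\HF^k(M,\phi^d)\cong\bigoplus_{p+q=k}H^p\big(Y,\wedge^q\cT_Y\otimes\cO(d)\big).
\]
In particular $b_k(M)=\sum_{p+q=k}h^{n-q,p}(Y)$. When $n=3$ this says that $h^{1,1}(M)=h^{2,1}(Y)$ and $h^{2,1}(M)=h^{1,1}(Y)$.
\end{theorem}

The correspondence is summarized in the following table.
\begin{center}
\begin{tabular}{c|c}
\toprule
$A$-\textbf{side} & $B$-\textbf{side}\\ \midrule
monodromy $\phi$ & ample line bundle $\cO(1)$\\
Seidel class $S$ & section of $\cO(1)$\\
singular fiber $X_0$ & affine open set $Y_S$\\
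class in $H^n(M)$ nonzero on the vanishing tori & trivialization of $\wedge^n\cT_Y$\\
\bottomrule
\end{tabular}
\end{center}

\begin{remark}
We do not prove that $Y$ is smooth, or even normal, and it is not expected always to be smooth \cite[\S2]{BH}. For a class of Batyrev degenerations, $Y$ is the Batyrev mirror \cite[Theorem 1.5]{BH}. We do not compare $R$ with the ring of Gross and Siebert \cite{GS}, and we do not claim that the isomorphisms of Theorem \ref{thm:all} are multiplicative for small $d$.
\end{remark}

\subsection*{Notation and Conventions}

Coefficients are in the universal Novikov field $\Lambda$ over $\CC$, with variable $T$, valuation $\val$ and valuation ring $\Lambda_0$. The valuation of a vector or matrix is the least valuation of its entries. A Floer solution of topological energy $E$ is counted with weight $\pm T^E$. We use $\iota_{X_H}\omega=-dH$. A minimum of a small Hamiltonian has degree $0$, and increasing the Hamiltonian gives continuation maps over $\Lambda_0$. The loop defining $\phi$ is oriented so that sections over the disk give classes in $\HF^\ast(\phi)$. We write $e_i$ for the basis of $\ZZ^I$, and put $\mathbf 1=\sum e_i$ and $a(k)=\sum a_ik_i$.

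\section{$B$-model calculation}\label{sec:B}

\subsection{Deformations of the Stanley--Reisner scheme}

The skeleton $B$ is a connected, closed, orientable pseudomanifold. It is homeomorphic to the dual complex of a minimal dlt model, and is a deformation retract of the dual complex of $X_0$ \cite{NX}. In particular $H^1(B;\QQ)=0$, since $b_1(M)=0$. Its links are dual complexes of log Calabi--Yau pairs, which have no rational cohomology strictly between the bottom and top degrees \cite[Theorem 2]{KX}. Hence $B$ is an orientable rational homology manifold.

The Stanley--Reisner ring $\CC[B]$ has a basis of monomials whose supports are faces of $B$. Its Proj is a union of projective spaces $\PP_\sigma$, one for each $n$-simplex $\sigma$. For an orientable rational homology manifold this scheme is Gorenstein with trivial dualizing sheaf, and $H^p(\cO)=H^p(B;\CC)$; see \cite[Chapter II]{St} and \cite{Gra}.

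\begin{lemma}\label{lem:SR}
Let $R^\circ$ be a commutative graded $\Lambda_0$-algebra, free of finite rank in each weight, with $R^\circ\otimes_{\Lambda_0}\CC=\CC[B]$. Then $Y=\Proj(R^\circ\otimes\Lambda)$ is reduced, connected and Gorenstein of pure dimension $n$. It has trivial dualizing sheaf and at most normal crossings in codimension one. For each irreducible component $Y'$ there is a simplex $\sigma$ such that every element of $R^\circ$ vanishing on $Y'$ restricts to zero on $\PP_\sigma$.
\end{lemma}

\begin{proof}
By Nakayama's lemma $R^\circ$ is finitely generated. It is flat over a domain, so it is finitely presented \cite[I.3.4.7]{RG}. Being reduced, being Gorenstein, and having $h^0(\cO)=1$ therefore pass from the special fiber to $Y$. As $H^1(\cO)=0$ on the special fiber, a trivializing section of the dualizing sheaf lifts.

The closure of a subvariety of $Y$ is flat over $\Lambda_0$, so its special fiber has the same dimension. For $Y'$ this special fiber contains some $\PP_\sigma$, which gives the last assertion. For a divisor, it contains a point where $\Proj\CC[B]$ is smooth or has the form $xy=0$. A deformation of the latter is \'etale locally $xy=h(z)$, which is singular in codimension one only if $h=0$.
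\end{proof}

\subsection{Recognizing polyvector fields}

\begin{proposition}\label{prop:rec}
Let $Y$ be as in Lemma \ref{lem:SR}. Let $\cA=\bigoplus_{q\ge0}\cA^q$ be a sheaf of graded-commutative algebras with $\cA^0=\cO_Y$ and each $\cA^q$ coherent. Assume the following.
\begin{enumerate}
\item[(a)] There is an $\cO_Y$-linear map $df\mapsto\iota_f$ from $\Omega^1_Y$ to the $\cO_Y$-linear derivations of $\cA$ of degree $-1$.
\item[(b)] Locally, $\cA^1$ is generated by sections $\xi$ for which every $\cA^q$ has a $\Lambda$-linear operator $L_\xi$ with $L_\xi(fx)=fL_\xi x+(\iota_f\xi)x$.
\item[(c)] On each component of $Y$, the generic rank of $\cA^q$ is at most $\binom nq$.
\item[(d)] There is a global section $\tau$ of $\cA^n$ such that each component of $Y$ has rational functions $f_1,\dots,f_n$ for which the matrix $\big(\iota_{f_i}\,\iota_{f_1}\cdots\widehat{\iota_{f_j}}\cdots\iota_{f_n}\tau\big)_{i,j}$ is invertible.
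\end{enumerate}
Then on the smooth locus, the map $\cA^1\to\cT_Y$, $\xi\mapsto(f\mapsto\iota_f\xi)$, and the multiplication maps $\wedge^q\cA^1\to\cA^q$ are isomorphisms.
\end{proposition}

\begin{proof}
At the generic point of a component, (d) gives $\xi_1,\dots,\xi_n\in\cA^1$ with $\iota_{f_i}\xi_j=\delta_{ij}$. Applying the $\iota_{f_i}$ shows that the exterior monomials in the $\xi_j$ are independent, and by (c) they form a basis. So $\tau$ is generically a nonzero multiple of $\xi_1\cdots\xi_n$. Since $Y$ is reduced, the multiderivation
\[
\Pi(h_1,\dots,h_n)=\iota_{h_1}\cdots\iota_{h_n}\tau
\]
is alternating everywhere. It is nonzero on each component.

Pair $\Pi$ with a generator $\Omega$ of the dualizing sheaf. Near a normal crossing $xy=0$, the form $\Omega$ has a simple pole on each branch. Every derivation $D$ satisfies $xDy+yDx=0$, so it is tangent to the double locus. Thus $\langle\Pi,\Omega\rangle$ is regular in codimension one on the normalization of $Y$. It is therefore a nonzero constant on each component, and $\Pi$ has no zero on the smooth locus.

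Now work on the smooth locus. The sections $\iota_{h_2}\cdots\iota_{h_n}\tau$ show that $\cA^1\to\cT_Y$ is onto. By (b), each $\cA^q$ locally admits a connection. A coherent sheaf with a connection on a smooth variety in characteristic zero is locally free. Comparing ranks gives $\cA^1\cong\cT_Y$. Finally, the contractions split $\wedge^q\cA^1\to\cA^q$, and both sides have rank $\binom nq$.
\end{proof}

\section{Standard models for the monodromy}\label{sec:model}

We need representatives of $\phi$ that are built from commuting circle actions. Related models appear in \cite{McL,FP}. We give a direct construction, using Donaldson's observation \cite{Do} that a nearly complex subspace is symplectic. We allow ourselves to multiply the K\"ahler form by a constant, which only rescales the exponents of $T$.

\subsection{Commuting circle actions}

Let $s_i$ be the canonical section of $L_i=\cO(D_i)$. Identify $\bigotimes L_i$ with $\cO_X$ so that $\prod s_i=\pi$, and choose Hermitian metrics making this an isometry. Let $w_i$ denote the fiber coordinates on $\bigoplus L_i$. For a fixed small $\lambda>0$, the form $\omega+\lambda\sum dd^c\log(1+|w_i|^2)$ extends to a K\"ahler form on the fiberwise compactification by $(\PP^1)^I$.

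Choose a smooth nondecreasing function $b$ that is $0$ on $[0,1]$, positive on $(1,\infty)$, and $1$ on $[2,\infty)$. For $u\in[0,1]$ and $\eta>0$ put
\[
X^u=\big\{(x,w):\ s_i(x)=\eta\,\big(1-u+u\,b(|w_i|)\big)\,w_i\ \text{ for all }i\big\},\qquad \pi^u=\prod_iw_i .
\]
Then $X^0$ is a graph over $X$, and $\pi^0$ is a constant multiple of $\pi$. Each $\pi^u$ is proper over a small disk.

\begin{lemma}\label{lem:sympl}
For small $\eta$, the $X^u$ form a smooth family of symplectic manifolds. The sets $\{w_i=0\}$ are transverse symplectic divisors, and away from them $\pi^u$ is a submersion with symplectic fibers.
\end{lemma}

\begin{proof}
Use the Chern connections to write tangent vectors as $(\zeta,\dot w)$. The squared norm is comparable to $|\zeta|^2+\sum|\dot w_i|^2(1+|w_i|^2)^{-2}$. Fix $\eta_0$ so that, at any point, the forms $\nabla s_i$ with $|s_i|\le\eta_0$ are uniformly independent.

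At a point of $X^u$, let $I_1=\{i:|w_i|\le2\}$. For these indices $|s_i|\le2\eta$. The remaining equations are holomorphic and cut out a complex subspace $V=\{\eta\dot w_i=\nabla_\zeta s_i,\ i\notin I_1\}$. The tangent space of $X^u$ is the kernel in $V$ of $P+O(\eta)$, where $P=(\nabla_\zeta s_i)_{i\in I_1}$ is complex linear. For the fiber of $\pi^u$, replace $V$ by the complex subspace $V'$ on which $\sum\dot w_i/w_i=0$.

If $I_1$ is empty there is nothing to prove. Otherwise it suffices to show that $P|_{V}$ and $P|_{V'}$ have right inverses bounded independently of $\eta$, for then the kernels are $O(\eta)$-close to complex subspaces. Choose $\zeta$ with prescribed $\nabla_\zeta s_i$ for $i\in I_1$, and with $\nabla_\zeta s_i=0$ for the other indices with $|s_i|\le\eta_0$. For all $i\notin I_1$, the quantity $\dot w_i/w_i=\nabla_\zeta s_i/s_i$ is then bounded. The $\dot w_i$ with $i\in I_1$ are still free, which gives the statement about the divisors. A bounded choice of one of them solves the equation defining $V'$.
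\end{proof}

The form on $X^0\cong X$ is K\"ahler and cohomologous to the original one. The manifolds $\{|\pi^u|=\text{const}\}$ are fibered over the circle, and all carry the restriction of one closed two-form. So the monodromy of $X^1$ agrees with $\phi$ up to conjugation and Hamiltonian isotopy. From now on we work on $X^1$, and write $D_i$ for $\{w_i=0\}$ and $D=\bigcup D_i$.

Where $|w_i|<1$, the $i$-th equation of $X^1$ is just $s_i(x)=0$. Rotation of $w_i$ is therefore a Hamiltonian circle action there. Its moment map $r_i$ is an increasing function of $|w_i|$ that vanishes on $D_i$. Rescale the form so that $r_i=4$ when $|w_i|=1$. These actions commute, preserve every $r_j$, and are jointly free away from $D$. At any point the indices with $r_i<4$ span a simplex of the dual complex of $X_0$, so there are at most $n+1$ of them.

Put $N=\{\min r_i<1\}$ and $\vartheta=\frac1{2\pi}\arg\pi^1$. On $N\setminus D$ define $Z$ by $\iota_Z\omega=d\vartheta$. Each circle action increases $\vartheta$ at unit speed, so $Zr_i=1$ wherever $r_i<4$. By Lemma \ref{lem:sympl}, $Z$ is transverse to the level sets of $|\pi^1|$, and a small level set meets each orbit once. Thus $M$ is the symplectic reduction $\vartheta^{-1}(0)/Z$. The functions $m_i=r_i-\min_jr_j$ descend to $M$ wherever they are less than $2$.

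\subsection{Admissible Hamiltonians}

\begin{definition}
A smooth function $G$ on $\RR^I$ is \textbf{admissible of weight $d\in\ZZ$} if $G(r+t\mathbf 1)=G(r)-dt$, and $\partial_iG=0$ wherever $r_i-\min_jr_j\ge2$. For $y\in M$ we write $G(y)=G(m(y))$.
\end{definition}

The Hamiltonian flow of $G(r)$ commutes with $Z$, and its time-one map descends to a symplectomorphism $\phi_G$ of $M$. We have $\phi_{G+G'}=\phi_G\phi_{G'}$. In weight $0$, $G$ is an ordinary Hamiltonian on $M$. In weight $1$, $\phi_G$ is the return map of a level set of $G$. Any two hypersurfaces transverse to $Z$ are joined by sliding along $Z$, and their return maps are Hamiltonian isotopic. So in weight $d$, the map $\phi_G$ represents $\phi^d$.

A point is fixed by $\phi_G$ exactly when $k=-\nabla G$ lies in $\ZZ^I$. We call $k$ its \emph{slope}. If $G$ is convex, then all $k_i\ge0$.

\begin{lemma}\label{lem:deg}
After a sufficiently small nondegenerate perturbation of $\phi_G$, the generators near the fixed points of slope $k$ have degree in $[2a(k),2a(k)+2n]$. In particular, for convex $G$ the Floer complex lies in nonnegative degrees.
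\end{lemma}

\begin{proof}
Near such a point, $\phi_G$ is the time-one map of the weight-zero function $G+\langle k,r\rangle$, which has a critical point there. The relative volume form vanishes to order $a_i$ along $D_i$, so its phase has degree $a_i$ around the $i$-th circle. The grading of $\phi_G$ therefore differs from that of this local flow by $2a(k)$. Because the $r_i$ commute, the linearized flow is a path of shears. Its mean index is zero, and Conley--Zehnder indices of nearby paths have absolute value at most $n$ \cite{SZ}.
\end{proof}

For $c\in[-\frac12,\frac12]^I$ and small $\delta>0$, let $g_c$ be the convolution of $\max_i(c_i-r_i)$ with a product of even probability densities that are smooth, and positive exactly on $(-\delta,\delta)$. This function is convex and admissible of weight $1$, and $-\nabla g_c$ has nonnegative entries with sum $1$. The fixed set of $\phi_{g_c}$ is the disjoint union of the sets
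\[
F_i(c)=\{c_i-r_i\ge c_j-r_j+2\delta\ \text{ for all }j\ne i\},
\]
and $g_c=c_i-r_i$ on $F_i(c)$. Setting $w_i=0$ identifies $F_i(c)$ with the complement in $D_i$ of a regular neighborhood of the other divisors. In particular it is connected.

\begin{lemma}\label{lem:morse}
The map $\phi_{g_c}$ has arbitrarily small perturbations whose generators are the critical points of Morse functions on the $F_i(c)$ that increase towards the boundary. A critical point on $F_i(c)$ has degree $2a_i$ plus its Morse index. Each of these functions may be taken to have a single local minimum, at any prescribed interior point.
\end{lemma}

\begin{proof}
Near $F_i(c)$ the map is the flow of $g_c+r_i$. This is a nonincreasing function of the independent variables $x_j=r_j-r_i$, and its Hessian vanishes on $F_i(c)$. Add $\epsilon f$, where near the boundary $f=\sum_j\chi_j(x_j)$. Here $\chi_j$ has negative derivative until slightly beyond the wall of $F_i(c)$, and is zero afterwards. The sum has no critical points in this collar. Further inside, extend $f$ by any Morse function. For small $\epsilon$, all fixed points lie where the Hamiltonian is $C^2$-small, so they are critical points. A single minimum can be arranged because $F_i(c)$ is connected.
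\end{proof}

\section{Background on operations on fixed point Floer cohomology}\label{sec:ops}

\subsection{Algebraic structures}

Since $c_1(M)=0$, holomorphic spheres sweep out a set of codimension four in any generic family of fibers. All operations can therefore be defined by the methods of \cite{HS,PSS}. We use the following standard structures; see \cite{Se1,Se2,Se4}.

First, conjugation by $\phi$ is an automorphism $\mathsf C$ of the algebra $\bigoplus_{d\in\ZZ}\HF^\ast(\phi^d)$, and
\begin{equation}\label{eq:comm}
\mathsf C^dx=x,\qquad xy=(-1)^{|x||y|}\,\mathsf C^d(y)\,x\qquad\text{for }x\in\HF^\ast(\phi^d).
\end{equation}
So every $s\in R_1$ is invariant and central, and $sy$ is invariant for every $y$. We have $\HF^\ast(\id)=H^\ast(M;\Lambda)$, and multiplication by a class of weight zero is given by a point constraint on a dual cycle.

Second, Hamiltonian perturbations of the powers of $\phi$ are the objects of an $A_\infty$-category $\cG$. It is the Fukaya category of their graphs, with disks unfolded to spheres. The complex $\CF(\alpha,\beta)=\CF(\alpha^{-1}\beta)$ is generated by the points $y$ with $\alpha(y)=\beta(y)$, after perturbation if necessary. Hamiltonian isotopic objects are isomorphic. Let $D^\pi\cG$ be the split-closed derived category. It has natural isomorphisms $\Hom(E,E')^\vee\cong\Hom^{2n}(E',E)$, induced by traces $\int:\Hom^{2n}(E,E)\to\Lambda$. Classes in $H^\ast(M)$ act on it by natural transformations of the identity, through the closed-open map.

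\subsection{Energy estimates}

Degenerate Floer data will be perturbed by Hamiltonians of size $\epsilon$ in $C^\infty$. We write $o(1)$ for quantities that tend to zero with $\epsilon$. We write $\hbar$ for a positive constant independent of $\epsilon$, which may shrink during an argument.

Let $G$ be convex and admissible of weight $d$. By Lemma \ref{lem:deg}, a class $x\in R_d$ has a unique cocycle representative for each small perturbation of $\phi_G$. Its valuation is Lipschitz in the perturbation, so it has a limit $\val_G(x)$ as $\epsilon\to0$. We have
\begin{equation}\label{eq:val}
\val_{G'}(x)\ge\val_G(x)+\min(G'-G),\qquad \val_{G+G'}(xx')\ge\val_G(x)+\val_{G'}(x'),
\end{equation}
where $G$ and $G'$ have equal weight in the first inequality. That inequality is the usual estimate for continuation maps. For the second, give a sphere with inputs at $z_j$ the Hamiltonian one-form $\sum G_j\beta_j$, where $\beta_j$ is closed, cohomologous to $\frac1{2\pi}d\arg(z-z_j)$ up to the orientation convention, and standard on the ends. This connection is flat, because the $G_j$ commute. The same construction applies to families of spheres.

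We shall test classes by letting them act on a nondegenerate complex, as in the low-energy arguments of \cite{Se3}. A \emph{probe} is a Hamiltonian diffeomorphism $\psi$ close to the identity whose graph is transverse to the finitely many graphs $\phi_H$ occurring in the argument at hand. We fix $\psi$ before letting $\epsilon\to0$, and we do not perturb the Hamiltonians of the complexes $\CF(\psi,\phi_H)$.

\begin{lemma}\label{lem:loc}
Consider an operation $\CF(\psi,\phi_H)\to\CF(\psi,\phi_{H'})$, possibly with further inputs in complexes $\CF(\phi_{G_j})$. Suppose it is an $A_\infty$-product or is defined by a compact family of spheres, and that its connection is flat when $\epsilon=0$. Then every solution has energy at least $-o(1)$, and a solution of energy less than $\hbar$ has the following properties.
\begin{enumerate}
\item Its input in $\CF(\psi,\phi_H)$ and its output are the same point $y$.
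\item Its $j$-th further input lies near the fixed points of slope $-\nabla G_j(y)$.
\item At any marked point it is close to the horizontal section through $y$.
\end{enumerate}
Likewise, a continuation solution of energy less than $\hbar$ between two small perturbations of $\phi_G$ preserves the slope.
\end{lemma}

\begin{proof}
The total curvature is $o(1)$, so the topological and geometric energies differ by $o(1)$. If the energy is small, the mean value inequality makes the covariant derivative uniformly small. The solution is then nearly horizontal on each thick part of the domain. Each circle in an end or a neck passes near a fixed point of the corresponding unperturbed map. For the ends and necks between the probe input and the output, these fixed points form a finite set independent of $\epsilon$, so the point cannot change. On the other ends, fixed sets of different slopes are at positive distance from each other.
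\end{proof}

In particular, the differential of $\CF(\psi,\phi_H)$ has valuation at least $\hbar$. So a chain homotopy of valuation at least $-o(1)$ between maps of such complexes does not change their matrices modulo $T^\hbar$.

\begin{definition}
Let $G$ be convex and admissible of weight $d$, and let $U$ be an open set on which $\phi_G$ is the identity. A class $x\in R_d$ is a \textbf{unit for $G$ on $U$} if $\val_G(x)\ge0$ and the following holds. For every admissible $H$, probe $\psi$ and generator $y\in U$ of $\CF(\psi,\phi_H)$, the $(y,y)$ entry of multiplication by $x$,
\[
\CF(\psi,\phi_H)\to\CF(\psi,\phi_{H+G}),
\]
has valuation $o(1)$.
\end{definition}

By Lemma \ref{lem:loc} these matrices are diagonal modulo $T^\hbar$. Hence, by associativity, a product of units for $G$ and $G'$ on $U$ is a unit for $G+G'$ on $U$.

\section{Computation of the Seidel classes}\label{sec:seidel}

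\subsection{Counting sections}

The total space need not be semipositive. We control bubbling by using the fact that its canonical divisor is effective.

\begin{proposition}\label{prop:seidel}
The dimension of $R_1$ is the number of essential components.
\end{proposition}

\begin{proof}
The upper bound follows from Lemma \ref{lem:morse}. For the lower bound we construct one cocycle for each essential index $v$.

\emph{The moduli spaces.} Fix a small ball $\mathbb B_v\subset D_v$ on which all other $r_i$ exceed $4$. Near it, $r_v$ and $\vartheta$ are action-angle coordinates in the normal direction, so $N$ is a symplectic product of $\mathbb B_v$ with a disk. Let $g=g_c$, where all $c_i$ equal a small number $c>\delta$ to be chosen last. Then $\{g\ge0\}$ is a compact neighborhood of $D$ bounded by the mapping torus of $\phi_g$. Attach a cylindrical end along $Z$, and call the result $W$. It contains the products $\mathbb B_v\times\CC$. We measure energy by $\omega$ on the compact part, and cut off the area form of the base at the start of the end. The planes $\{\mathrm{pt}\}\times\CC$ then all have the same energy $c'\le 3c$.

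Along the end, monotonically switch on a $C^2$-small Hamiltonian $f\ge0$, independent of $c$. We take $f$ to be supported in the balls, and to be a positive definite quadratic form on a smaller ball $\mathbb B'_v$ about the center $y_v$. Add an $\epsilon$-perturbation away from the $\mathbb B'_v$. The resulting Floer complex lies in nonnegative degrees, and the $y_v$ are generators of degree zero.

Choose a tame almost complex structure on $W$ that makes the projection of the end to the cylinder holomorphic, is close to a product on $\mathbb B_v\times\CC$, and preserves the inessential divisors. For the last condition, take it invariant under the $i$-th circle action along $D_i$. Choose it generically subject to these conditions. Consider unparametrized holomorphic planes $u$ asymptotic to a generator $x$, with $u\cdot D_i=\delta_{vi}$ for all $i$. Put $K=\sum a_iD_i$. Any plane asymptotic to a generator is somewhere injective and is not contained in $K$. It is therefore regular, and moves in a space of dimension
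\[
\deg x-2K\cdot u .
\]
For our planes $K\cdot u=0$.

\emph{Compactness.} Suppose $\deg x\le1$. A limit \cite{BEHWZ} consists of a plane $u'$ asymptotic to some $x'$, a chain of Floer cylinders from $x'$ to $x$, and spheres. The cylinders have nonnegative index, so $\deg x'\le1$, and they meet no spheres \cite{HS}. Positivity of intersections gives $K\cdot u'\ge0$, while regularity gives $2K\cdot u'\le\deg x'$. So $u'$ is disjoint from $K$.

A nonconstant sphere meeting $u'$ is therefore not contained in $K$, and so has $c_1\le0$. Its underlying simple sphere is regular, or lies in a fiber of the end and is regular in the family of fibers. Such spheres sweep out a set of codimension at least four, and the planes $u'$ sweep out at most three dimensions. Generically they do not meet. Thus no spheres occur, and the count of rigid planes is a cocycle $\Theta_v$ of degree zero.

\emph{Independence.} A plane asymptotic to $y_w$ that leaves $\mathbb B'_w\times\CC$ has energy at least some $\hbar$ independent of $c$. Indeed, its projection to $\mathbb B'_w$ solves Floer's equation for $f$ over the end, and is holomorphic elsewhere. Crossing a fixed shell about $y_w$ costs a definite amount of energy, by the mean value inequality in the first case and by monotonicity in the second.

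A plane that stays inside has $u\cdot D_i=\delta_{wi}$ and energy $c'$. For the product structure, the energy identity and $f\ge0$ force its projection to be constant. The same identity for the linearization shows that this plane is regular. Both conclusions about the count persist under a small change of almost complex structure. So the coefficient of $y_w$ in $\Theta_v$ is $\pm\delta_{vw}T^{c'}$ modulo $T^\hbar$. If $3c<\hbar$, the $\Theta_v$ are independent, and there are no coboundaries in degree zero.
\end{proof}

\begin{corollary}\label{cor:count}
We have $\dim R_d=\dim\CC[B]_d$. For each $q$,
\[
\dim\HF^q(\phi^d)\le\tbinom nq\dim R_d+O(d^{n-1}).
\]
\end{corollary}

\begin{proof}
Make a base change of order $d$, and resolve using the standard unimodular subdivision of the dilated simplices \cite{KKMS}. This gives a projective semistable model with monodromy $\phi^d$. Its components $D_k$ are indexed by the $k\in\ZZ^I_{\ge0}$ with $\sum k_i=d$ whose support is a face of the dual complex of $X_0$. The coefficient of $D_k$ in the canonical divisor is $a(k)$. Proposition \ref{prop:seidel} now gives the first claim.

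For the second, apply Lemma \ref{lem:morse} to this model. Only components with $2a(k)\le q$ contribute. If the support of $k$ is an $n$-simplex of $B$, then $D_k$ is toric and $F_k$ is the product of an $n$-torus and a ball. It contributes $\binom nq$ generators. There are $O(d^{n-1})$ other components with $2a(k)\le q$. They fall into finitely many isomorphism types, independent of $d$, because the subdivision is periodic.
\end{proof}

\subsection{Seidel classes as units}

\begin{lemma}\label{lem:unit}
For every $c$ there is a class $S(c)\in R_1$ that is a unit for $g_c$ on the interior of $F_v(c)$, for all essential $v$.
\end{lemma}

\begin{proof}
Use the perturbations of Lemma \ref{lem:morse} with one minimum on each $F_v(c)$. By Proposition \ref{prop:seidel} every cochain of degree zero is closed, so these minima form a basis of $R_1$. By Lemma \ref{lem:loc}, the change of basis between two perturbations is diagonal modulo $T^\hbar$. The matrix and its inverse both have valuation at least minus the size of the perturbations. So the valuations of its diagonal entries are bounded in absolute value by that size.

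It follows that, if we fix one small perturbation and let the other tend to zero, these valuations converge. Rescale the first basis by the corresponding small powers of $T$, and let $S(c)$ be the sum of its elements. Every coefficient of $S(c)$ then has valuation $o(1)$, for every choice of Morse functions.

Let $y$ be a generator of $\CF(\psi,\phi_H)$ in the interior of $F_v(c)$. Changing the perturbation changes multiplication by $S(c)$ by a chain homotopy of valuation at least $-o(1)$. We may therefore use a perturbation $\epsilon f$ whose minimum on $F_v(c)$ is at $y$, with $f(y)=0$. We may also replace the target $\phi_{H+g_c}$ by $\phi_H\phi_{g_c+\epsilon f}$, since that continuation map is diagonal modulo $T^\hbar$ with entries of valuation $o(1)$.

The bundle over the pair of pants is now flat. All solutions have nonnegative energy, and the only one of energy zero with input $y$ is the constant section at $y$. It has index zero, and it is regular by the linearized energy identity. So the $(y,y)$ entry for the minimum on $F_v(c)$ has valuation zero. The other minima contribute terms of valuation at least $\hbar$, by Lemma \ref{lem:loc}.
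\end{proof}

\section{$A$-model computations}\label{sec:A}

Throughout this section, $\gamma=1/10$ and $\delta\ll\gamma$.

\subsection{The degree-zero ring}

For essential $v$, take $c_v=0$ and $c_i=-\gamma$ for $i\ne v$. Write $g_v=g_c$ and $\theta_v=S(c)$. The $\theta_v$ commute, by \eqref{eq:comm}. For a multi-index $k$ put $\theta^k=\prod\theta_v^{k_v}$ and $G_k=\sum k_vg_v$. On $M$ we have $g_v\le0$, and $g_v\le-\gamma/2$ wherever $m_v\ge\gamma$.

For an $n$-simplex $\sigma$ of $B$, let $U_\sigma=\{m_v<\gamma/2\text{ for all }v\in\sigma\}$. On this set $m_i\ge2$ for $i\notin\sigma$. If $k$ is supported in $\sigma$, then $G_k=-\langle k,m\rangle$ on $U_\sigma$, and $\theta^k$ is a unit for $G_k$ there.

For $y\in M$ and $x\in R_d$ define
\[
\nu_y(x)=\sup_G\big(\val_G(x)-G(y)\big),
\]
where $G$ runs over convex admissible functions of weight $d$. By \eqref{eq:val} we have $\nu_y(xx')\ge\nu_y(x)+\nu_y(x')$. A regularized maximum of two convex admissible functions of the same weight is again one, so also $\nu_y(x+x')\ge\min(\nu_y(x),\nu_y(x'))$.

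\begin{lemma}\label{lem:upper}
Let $k$ be supported in $\sigma$, let $y\in U_\sigma$, and suppose $\val_{G_k}(x)\ge0$. Suppose that, for every probe fixing $y$, the $(y,y)$ entry of $x:\CF(\psi,\id)\to\CF(\psi,\phi_{G_k})$ has valuation $o(1)$. Then $\nu_y(x)=\langle k,m(y)\rangle$.
\end{lemma}

\begin{proof}
Taking $G=G_k$ gives one inequality. If it is strict then, after adding a constant, some $G$ has $G(y)<G_k(y)$ and $\val_G(x)>0$. Let $G'$ be a regularized maximum of $G$ and $G_k$ that equals $G_k$ near $y$. Then $\val_{G'}(x)>0$, so $x:\CF(\psi,\id)\to\CF(\psi,\phi_{G'})$ has valuation bounded away from zero.

On the other hand, this map is homotopic to multiplication into $\CF(\psi,\phi_{G_k})$ followed by a monotone continuation map, through a homotopy of valuation at least $-o(1)$. The continuation map is defined over $\Lambda_0$. Its only solution of energy zero at $y$ is the constant one, so its $(y,y)$ entry has valuation zero. The $(y,y)$ entry of the composite therefore has valuation $o(1)$, a contradiction.
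\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
Let $x=\sum c_k\theta^k$ be a combination of monomials of weight $d$ supported on faces of $B$, with $\min\val c_k=0$. Since $g_v\le0$, we have $\nu_y(x)\ge0$ for all $y$. On $U_\sigma$, the monomials not supported in $\sigma$ have $\nu_y\ge\gamma/2$. The others have $\nu_y(\theta^k)=\langle k,m(y)\rangle$, by Lemma \ref{lem:upper}. For generic $y\in U_\sigma$ the terms $c_k\theta^k$ supported in $\sigma$ take distinct values, so
\begin{equation}\label{eq:nu}
\nu_y(x)=\min_{\operatorname{supp}k\subset\sigma}\big(\val c_k+\langle k,m(y)\rangle\big)
\end{equation}
whenever the right side is less than $\gamma/2$. Choose $\sigma$ containing the support of a term with $\val c_k=0$, and let $m(y)\to0$ in $U_\sigma$. This gives $\inf_y\nu_y(x)=0$.

The face monomials are therefore independent, and by Corollary \ref{cor:count} they form a basis. So $R$ is generated by $R_1$, and it is central by \eqref{eq:comm}. Their $\Lambda_0$-span $R^\circ$ is defined in each weight by $\inf_y\nu_y\ge0$, so it is a subring. If the support of $k$ is not a face, then at every $y$ it contains an index with $m_v\ge2$. Hence $\theta^k\in T^{\gamma/2}R^\circ$. Thus $R^\circ\otimes\CC=\CC[B]$, and Lemma \ref{lem:SR} applies.
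\end{proof}

We record how to read off a leading term from a probe.

\begin{lemma}\label{lem:lead}
Let $k$ be supported in $\sigma$, let $\val_{G_k}(x)\ge0$, and let $\kappa\in\CC$. Suppose that for every $y\in U_\sigma$ and every probe fixing $y$, the $(y,y)$ entries of $x$ and $\kappa\theta^k$ on $\CF(\psi,\id)$ agree modulo $T^\hbar$. Then $x\in R^\circ$, and $x$ restricts to $\kappa\theta^k$ on $\PP_\sigma$.
\end{lemma}

\begin{proof}
We have $\nu_y(x)\ge-G_k(y)\ge0$, so $x\in R^\circ$. If $\theta^l$ occurs in $x|_{\PP_\sigma}$, then \eqref{eq:nu} gives $\langle l-k,m\rangle\ge0$ for all small generic $m\in\RR^\sigma/\RR\mathbf 1$. So $l=k$, and $x|_{\PP_\sigma}=\kappa'\theta^k$ for some $\kappa'\in\CC$. Then $\nu_y(x-\kappa'\theta^k)>\langle k,m(y)\rangle$ for small $m(y)$. If $\kappa\ne\kappa'$, this contradicts Lemma \ref{lem:upper}.
\end{proof}

\subsection{Koszul complexes and finite generation}

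We now choose $n+1$ Seidel classes so that one of them is a unit at each point of the essential part of $M$. The argument is in the spirit of descent for commuting covers \cite{Va}.

Choose generic $c^0,\dots,c^n\in\RR^I$ with entries in $(0,\gamma)$, except that $c^0_i\in(3\gamma,4\gamma)$ for inessential $i$. Put $h_j=g_{c^j}$ and $S_j=S(c^j)$. Let $U_j$ be the union of the interiors of the $F_v(c^j)$ with $v$ essential.

\begin{lemma}\label{lem:cover}
For small $\delta$, every point outside $\bigcup_jU_j$ satisfies $a(-\nabla h_0)\ge1$.
\end{lemma}

\begin{proof}
First, each $y\in M$ lies in the interior of some $F_i(c^j)$. Otherwise, for each $j$ there are two indices $p\ne p'$ with $m_p,m_{p'}<2$ and $|(c^j_p-r_p)-(c^j_{p'}-r_{p'})|\le2\delta$. These pairs are $n+1$ edges on at most $n+1$ vertices, so they contain a cycle. Summing around it gives a nontrivial signed sum of the $c^j_i$ of size at most $2(n+1)\delta$. This is impossible for generic $c^j$ and small $\delta$.

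Suppose $\partial_vh_0(y)\ne0$ for some essential $v$. Then $y\notin F_i(c^0)$ for inessential $i$. Moreover $r_i-r_v>2\gamma-2\delta$, so $y\notin F_i(c^j)$ for $j\ge1$ either. Hence $y\in\bigcup U_j$. At all other points, $-\nabla h_0$ is a probability vector supported on indices with $a_i\ge1$.
\end{proof}

Take the complexes $\CF(\phi^a,\phi^b)$ with $a\le b$ to lie in nonnegative degrees. Their degree-zero cocycles then form a subcategory of $\cG$ without higher products. We obtain an exact functor
\[
\sL:D^{\mathrm{perf}}(\operatorname{gr}R)\to D^\pi\cG,\qquad R(d)\mapsto\phi^d,
\]
and $C=\bigoplus_{d\in\ZZ}\CF(\phi^d)$ becomes an object of the derived category of graded $R$-modules. Let $\cK(e,d)$ be the image under $\sL$ of the Koszul complex of $S_0^e,S_1,\dots,S_n$, with first term $R(d)$ in degree zero.

\begin{proposition}\label{prop:kos}
There is a constant $q_0$ such that, for all $d>0$,
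\begin{enumerate}
\item[(i)] $\Hom^q(\id,\cK(1,d))=0$ for $q<2d-q_0$;
\item[(ii)] $\Hom^q(\id,\cK(2d,-d))=0$ for $|q|<2d-q_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider any $\cK(e,d')$. For $J\subset\{0,\dots,n\}$, put $d_J=d'+e$ if $0\in J$ and $d_J=d'$ otherwise. Represent the term indexed by $J$ by $\phi_{H_J}$, where
\[
H_J=d_Jh_0+\sum_{j\in J\setminus\{0\}}h_j .
\]
For $J\subset J'$ the function $H_{J'}-H_J$ is convex, so the corresponding Floer complex lies in nonnegative degrees. The cocycles representing $S_0^e,S_1,\dots,S_n$ therefore commute strictly and have no higher products. With Koszul signs they form a twisted complex. It is isomorphic to $\cK(e,d')$, because the convolution of a complex of objects is unique when there are no morphisms of negative degree from earlier terms to later ones \cite[Lemma 1.5]{Or}.

Compute morphisms to this twisted complex from a probe $\psi\cong\id$. The generators are pairs $(y,J)$ with $\psi(y)=\phi_{H_J}(y)$. The differential $\partial$ has valuation at least $-o(1)$, and preserves $y$ modulo $T^\hbar$, by Lemma \ref{lem:loc}.

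For each $y\in\bigcup U_j$ that occurs, choose $j=j(y)$ with $y\in U_j$. If $j\notin J$, then $(y,J)$ is a generator exactly when $(y,J\cup\{j\})$ is. Consider the square block of $\partial$ from all generators of the first kind to all those of the second. Modulo $T^\hbar$ it is triangular with respect to inclusion of the sets $J$. Its diagonal entries have valuation $o(1)$, by Lemma \ref{lem:unit}. Its size is independent of $\epsilon$, so it is invertible for small $\epsilon$. Gaussian elimination leaves a complex generated by the $(y,J)$ with $y\notin\bigcup U_j$.

Take $\psi$ close enough to the identity. The remaining generators then lie near fixed points of $\phi_{H_J}$ outside $\bigcup U_j$. By Lemma \ref{lem:deg}, their degrees are within a fixed constant of $2d_J\,a(-\nabla h_0)$. In (i) we have $d_J\ge d$, and in (ii) we have $d_J=\pm d$. Lemma \ref{lem:cover} completes the proof.
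\end{proof}

\begin{corollary}\label{cor:fg}
Each $A^q$ is a finitely generated module over $P=\Lambda[S_0,\dots,S_n]$. In particular, the $S_j$ have no common zero on $Y$.
\end{corollary}

\begin{proof}
The part $C_{\ge0}$ of nonnegative weight has a minimal semifree resolution $P\otimes V$, where $V=H^\ast(C_{\ge0}\otimes^{\mathbb L}_P\Lambda)$. Each weight of $V$ is finite-dimensional. For $d>0$, the part of $V^q$ of weight $d+n+1$ is $\Hom^{q+n+1}(\id,\cK(1,d))$. By Proposition \ref{prop:kos}(i), each $V^q$ is finite-dimensional. The module $A^q$ is a subquotient of $P\otimes V^q$.
\end{proof}

\subsection{Polyvector fields}

We first construct a bracket. Given weights $d_1,\dots,d_l\ge1$ and distinct points $z_j\in\CC$, pull back the mapping torus of $\phi$ by the argument of $\prod(z-z_j)^{d_j}$. Choose an asymptotic marker at each $z_j$ along which this polynomial is positive to leading order, and use the positive real direction at infinity.

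These choices form a finite cover of the configuration space $\mathrm{Conf}_l(\CC)$. Its deck group acts on the inputs by powers of $\mathsf C$. Using the normalized transfer, every class in $H_p(\mathrm{Conf}_l(\CC);\QQ)$ therefore defines an operation of degree $-p$ on $\mathsf C$-invariant classes of positive weight. These classes include $R_1A$, so they suffice for the study of $\cA$.

Let $\{x,y\}$ be the operation given by one full turn of one point around another. The group $H_1(\mathrm{Conf}_3)$ is detected by the three pairwise winding numbers. In the loop defining $\{x,yz\}$, the first point goes once around the cluster formed by the other two. Meanwhile the marker of the cluster, and hence the cluster itself, makes $-d_x/(d_y+d_z)$ turns. Therefore
\begin{equation}\label{eq:leib}
\{x,yz\}=\{x,y\}z+(-1)^{|y||z|}\{x,z\}y-(-1)^{|x|}\frac{d_x}{d_y+d_z}\,x\{y,z\}.
\end{equation}

\begin{lemma}\label{lem:ab}
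The sheaf $\cA$ satisfies conditions (a) and (b) of Proposition \ref{prop:rec}.
\end{lemma}

\begin{proof}
Brackets between elements of $R$ vanish for degree reasons. For $s,s'\in R$ of equal positive weight, put
\[
\iota_{s,s'}x=s'\{s,x\}-s\{s',x\}.
\]
The last terms of \eqref{eq:leib} cancel in this combination, so $\iota_{s,s'}$ is an $R$-linear derivation. For $f=s/s'$ set $\iota_f=\iota_{s,s'}/s'^2$. By \eqref{eq:leib} again, $s\mapsto\{s,x\}$ is a derivation, and $f\mapsto\iota_fx$ is its extension to fractions. This proves (a).

For (b), work where $t\in R_1$ is nonzero. Let $\xi\in A^1$ be invariant of weight $e>0$, and put $Lx=t\{\xi,x\}+e\,\xi\{t,x\}$. If $s\in R_a$ and $x$ has weight $d$, then
\begin{align*}
\{\xi,sx\}&=\{\xi,s\}x+s\{\xi,x\}+\tfrac e{a+d}\,\xi\{s,x\},\\
\{t,sx\}&=s\{t,x\}-\tfrac1{a+d}\,t\{s,x\}.
\end{align*}
Hence $L(sx)=sLx+t\{\xi,s\}x$. So $L$ extends to the localization, and $L/t^{e+1}$ is the required operator for the section $\xi/t^e$.
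\end{proof}

For an $n$-simplex $\sigma$ of $B$, the rotations indexed by $\sigma$ whose angles sum to zero form an $n$-torus $\mathbb T_\sigma$ acting on $U_\sigma$. Its orbits are the vanishing tori of the corresponding point of $X_0$. The integral of the holomorphic volume form over such a torus tends to a nonzero residue, so the torus is nonzero in rational homology. Fix $\tau\in H^n(M;\QQ)$ that is nonzero on all these tori. As an element of $\HF^n(\id)$, it gives a global section of $\cA^n$.

\begin{proposition}\label{prop:top}
Label the vertices of $\sigma$ by $0,\dots,n$, and let $i_1,\dots,i_n\in\{1,\dots,n\}$. Put $x_0=\theta_0\tau$ and $x_p=\iota_{\theta_{i_p},\theta_0}\,x_{p-1}$. Then $x_n\in R^\circ$, and
\[
x_n|_{\PP_\sigma}=\pm\big\langle\tau,(e_{i_1}-e_0)\wedge\dots\wedge(e_{i_n}-e_0)\big\rangle\,\theta^k,\qquad k=(n+1)e_0+\sum_pe_{i_p}.
\]
Here the wedge product is taken in $H_n(\mathbb T_\sigma)$ and mapped to $M$ along an orbit.
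\end{proposition}

\begin{proof}
The class $x_n$ is given by a rational $n$-cycle $\mathcal P$ of configurations. These have $2n+1$ inputs $\theta_{v_j}$ at points $z_j$, and a marked point $z_\ast$ constrained to a cycle dual to $\tau$. We place $z_\ast$ next to the first input, on its marker. Use the flat connections $\sum g_{v_j}\beta_j$. This gives $\val_{G_k}(x_n)\ge0$.

Fix $y\in U_\sigma$. The horizontal section through $y$, evaluated at $z_\ast$, is obtained by acting on $y$ with $\pm\frac1{2\pi}\sum_j\arg(z_\ast-z_j)\,e_{v_j}$, up to homotopy. This defines a map $\rho$ from $\mathcal P$ to the orbit of $y$.

Expanding the operators $\iota$ writes $\mathcal P$ as a signed sum of $n$-tori, up to finite covers, with one circle for each bracket. Around the $p$-th circle a new input $\theta_v$ winds once about a cluster. That cluster has some total slope $k'$ and weight $d'$, which are the same in all terms, and it makes $-1/d'$ turns. So $\rho$ takes this circle to $\pm(e_v-k'/d')$. Subtracting the term $v=0$ from the term $v=i_p$ for each $p$, we find
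\[
\rho_\ast[\mathcal P]=\pm(e_{i_1}-e_0)\wedge\dots\wedge(e_{i_n}-e_0).
\]

Now let $x_n$ act on a probe fixing $y$. By gluing, the $(y,y)$ entry is given modulo $T^\hbar$ by the solutions over the family $\mathcal P$, with one more input for the probe, that satisfy the constraint at $z_\ast$. By Lemma \ref{lem:loc}, the evaluation at $z_\ast$ of a solution of energy less than $\hbar$ is close to $\rho$. Deform the evaluation map to $\rho$ along short geodesics. The count does not change modulo $T^\hbar$: breaking at the inputs $\theta_{v_j}$ cancels because they are cocycles, and breaking at the probe ends costs energy at least $\hbar$.

The constraint now involves only the parameter. It selects finitely many configurations, with signed count $\langle\tau,\rho_\ast[\mathcal P]\rangle$. Each of them gives a map homotopic to multiplication by $\theta^k$. Lemma \ref{lem:lead} completes the proof.
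\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Finite generation is Corollary \ref{cor:fg}, and $\cA$ is graded-commutative by \eqref{eq:comm}. We check the remaining conditions of Proposition \ref{prop:rec}.

Given a component $Y'$, take $\sigma$ as in Lemma \ref{lem:SR} and put $f_i=\theta_i/\theta_0$. By Proposition \ref{prop:top}, the matrix in (d), multiplied by $\theta_0^{2n+1}$, has entries in $R^\circ$. On $\PP_\sigma$ it restricts to a diagonal matrix with nonzero diagonal entries. So its determinant does not vanish identically on $Y'$, which proves (d).

As in the first paragraph of the proof of Proposition \ref{prop:rec}, conditions (a) and (d) show that $\cA^q$ has generic rank at least $\binom nq$ on every component. Corollary \ref{cor:count} bounds the leading coefficient of its Hilbert polynomial, and forces equality on every component. This is (c).
\end{proof}

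\subsection{Homogeneous coordinate rings}

Assume now that $Y$ is smooth. Then $\cA^q=\wedge^q\cT_Y$ everywhere, and $\tau$ trivializes $\cA^n$. We first show that the inessential components leave nothing behind in the Koszul complex.

\begin{proposition}\label{prop:zero}
For all $d\in\ZZ$ we have $\cK(1,d)=0$.
\end{proposition}

\begin{proof}
Let $\widetilde C$ be the complex of sheaves associated with $C$. Its cohomology sheaves are the $\cA^q$. We claim that the natural map
\begin{equation}\label{eq:pt}
\HF^{2n}(\id)\to H^{2n}(Y,\widetilde C)=H^n(Y,\cA^n)
\end{equation}
is nonzero. The scheme $\Xi=\{S_1=\dots=S_n=0\}$ is nonempty and disjoint from $\{S_0=0\}$, so it is finite. Let $Q$ be the Koszul complex of $S_1,\dots,S_n$, with last term $R$ in degree zero. On $Y$ it resolves $\cO_\Xi$. Put $C'=C\otimes^{\mathbb L}_RQ$, and consider
\[
H^n(C'_{n-d})\xrightarrow{S_0^{2d}}H^n(C'_{n+d})\longrightarrow\varinjlim_{S_0}H^n(C'_b)=H^0(\Xi,\cA^n).
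\]
For large $d$ both maps are isomorphisms, by parts (ii) and (i) of Proposition \ref{prop:kos} respectively.

Now take the map $Q(n-d)\to R[n]$ given by projecting to the first term and multiplying by $S_0^d$. On $Y$ it gives a generator of $\Ext^n(\cO_\Xi,\cO_Y)$. By Serre duality it induces a nonzero map $H^0(\Xi,\cA^n)\to H^n(Y,\cA^n)$. The resulting nonzero map on $H^n(C'_{n-d})$ factors through $H^{2n}(C_0)=\HF^{2n}(\id)$, which proves the claim.

Suppose that there is a nonzero morphism $\id\to\cK$, where $\cK$ is a shift of some $\cK(1,d)$. By duality in $D^\pi\cG$, the generator of $\HF^{2n}(\id)$ factors through it. That generator therefore comes from the complex of graded modules $\bigoplus_b\hom(\cK,\phi^b)$, which maps to $C$. Since $R$ is central, the cohomology of this complex has a finite filtration by subquotients of Koszul homology groups, on which every $S_j$ acts by zero. So its associated complex of sheaves is acyclic. This contradicts the claim about \eqref{eq:pt}.

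Hence $\Hom^\ast(\id,\cK(1,d))=0$ for all $d$. Composing with powers of $\phi$ gives $\Hom^\ast(\phi^a,\cK(1,d))=0$ for all $a$ and $d$. As $\cK(1,d)$ is built from the $\phi^a$, it is zero.
\end{proof}

The derived category of $Y$ is the quotient of $D(\operatorname{gr}R)$ by the subcategory generated by the twists of the Koszul complex. By Neeman's localization theorem \cite{Ne}, the functor $\sL$ descends to
\[
\sL:D^b(Y)\to D^\pi\cG,\qquad\cO(d)\mapsto\phi^d .
\]
Every cohomological functor of finite type on $D^b(Y)$ is representable \cite{BV}, so $\sL$ has a right adjoint. Write $E^\sharp$ for the result of applying this adjoint to $\sL E$. Thus $\Hom^\ast(E',E^\sharp)=\Hom^\ast(\sL E',\sL E)$, and there is a unit $E\to E^\sharp$.

Precomposition makes $\mathcal H^\ast(E^\sharp)$ an $\cA$-module, and every morphism $\sL E'\to\sL E[p]$ induces an $\cA$-linear map. For a coherent sheaf $E$, multiplication gives an isomorphism
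\begin{equation}\label{eq:sharp}
E\otimes\cA^\ast\cong\mathcal H^\ast(E^\sharp).
\end{equation}
For $E=\cO(b)$ this is the definition of $\cA$. The general case follows by resolving $E$ by sums of such sheaves, since $\cA$ is locally free and bounded.

\begin{lemma}\label{lem:split}
For every vector bundle $E$, the unit $E\to E^\sharp$ is split injective.
\end{lemma}

\begin{proof}
For $F\in D^b(Y)$ and $z\in\Ext^n(F,F)$, put $t_F(z)=\int\tau\circ\sL z$. By Serre duality, $t_F(z)=\operatorname{tr}(c_Fz)$ for a unique endomorphism $c_F$ of $F$. Since $\int$ is a trace and $\tau$ is a natural transformation, $c_F$ is natural in $F$.

Let $F=\cO_y$ be the structure sheaf of a closed point. By \eqref{eq:sharp},
\[
\Hom^{2n}(\sL\cO_y,\sL\cO_y)=\Ext^n(\cO_y,\cO_y\otimes\cA^n).
\]
This line is spanned by $\tau\circ\sL z$ for any $z\ne0$, because $\tau$ generates $\cA^n$ at $y$. The trace $\int$ is nonzero on it, being dual to the identity of $\sL\cO_y$. So $c_{\cO_y}\ne0$.

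Naturality for the maps $E\to\cO_y$ now shows that $c_E$ is invertible. For any nonzero $x:F\to E$ there is therefore an $x':E\to F[n]$ with $t_E(xx')\ne0$, and so $\sL x\ne0$. Thus the unit is a monomorphism, and monomorphisms in a triangulated category split.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
We extend a splitting in degree one by taking products, as in \cite{DI}. By Lemma \ref{lem:split} and \eqref{eq:sharp}, the truncation of $E^\sharp$ in degrees at most one is $E\oplus(E\otimes\cT_Y)[-1]$. The second summand gives, by adjunction, a morphism
\[
\alpha_E:\sL(E\otimes\cT_Y)\to\sL E[1].
\]
Under \eqref{eq:sharp}, $\alpha_E$ induces the $\cA$-linear map given by multiplication $\cT_Y\otimes\cA^\ast\to\cA^{\ast+1}$.

Compose these morphisms for $E=\cT_Y^{\otimes(q-1)},\dots,\cT_Y,\cO_Y$, and use adjunction again. We get a map $\cT_Y^{\otimes q}[-q]\to\cO_Y^\sharp$ that induces the wedge product on $\mathcal H^q$. Restricting to alternating tensors and summing over $q$ gives a quasi-isomorphism
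\[
\bigoplus_q\wedge^q\cT_Y[-q]\xrightarrow{\ \sim\ }\cO_Y^\sharp .
\]
Finally, $\HF^k(\phi^d)=\Hom^k(\sL\cO_Y(-d),\sL\cO_Y)=H^k(Y,\cO_Y^\sharp(d))$, which proves the formula.

For $d=0$, use $\HF^\ast(\id)=H^\ast(M;\Lambda)$ and $\wedge^q\cT_Y\cong\Omega_Y^{n-q}$. When $n=3$, both $M$ and $Y$ have $h^{1,0}=h^{2,0}=0$. The cases $k=2$ and $k=3$ then give the two equalities of Hodge numbers.
\end{proof}

\end{document}
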